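\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Qq}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\DeclareMathOperator*{\Ee}{\mathbf{E}}
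\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Equidistribution of roots modulo primes]{Equidistribution of
  roots modulo primes for Galois groups with elements of order at most
  three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that the roots of an irreducible monic polynomial of degree
  at least two are equidistributed, with a power saving, modulo the
  primes at which it splits, provided that every element of its Galois
  group has order at most three. This settles the conjecture on roots
  of congruences to prime moduli for all normal polynomials with such
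  a group, for instance any group of exponent three.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\in\Zz[X]$ be monic and irreducible, of degree $n\ge 2$.
Hooley~\cite{hooley} showed that the fractions $a/q$ with
$f(a)\equiv 0\mods q$ are equidistributed in $\Rr/\Zz$ when $q$ runs
over all integers, and Kowalski and Soundararajan~\cite{ks} traced
this to a general property of the Chinese Remainder Theorem. That
mechanism is absent when the modulus is prime. Equidistribution is
conjectured there as well (see~\cite[Conjectures A.1 and A.2]{ks}),
and for $n=2$ it is a theorem of Duke, Friedlander and
Iwaniec~\cite{dfi} and T\'oth~\cite{toth}. No polynomial of higher
degree seems to have been treated in the literature
(compare~\cite[\S 6]{ms}). In this paper we prove the conjecture for
families of polynomials of arbitrarily large degree. They are singled
out by a condition on the Galois group $G$ of the splitting field.

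\begin{assumption}\label{ass}
  Every element of $G$ has order $1$, $2$ or $3$.
\end{assumption}

This holds for all groups of exponent $2$ or $3$, abelian or not, for
$S_3$ and $A_4$, and more generally for the Frobenius groups
$(\Zz/3\Zz)^r\rtimes\Zz/2\Zz$ and $(\Zz/2\Zz)^{2r}\rtimes\Zz/3\Zz$.

By the \emph{discrepancy} of a finite family of points of
$(\Rr/\Zz)^r$ we mean the supremum, over all boxes, of the absolute
difference between the proportion of the points in the box and its
volume.

\begin{theorem}\label{thm1}
  Let $f\in\Zz[X]$ be monic and irreducible of degree $n\ge2$, and
  suppose that its Galois group satisfies
  \textup{Assumption~\ref{ass}}. Let $p$ run over the primes up to $x$
  modulo which $f$ has $n$ distinct roots, and let $a$ run over these
  roots. There exists $\delta>0$ such that, for large $x$, the points
  $$
  \Big(\frac ap,\frac{a^2}{p},\ldots,\frac{a^{n-1}}{p}\Big)\in(\Rr/\Zz)^{n-1}
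  $$
  have discrepancy $\ll_f x^{-\delta}$.
\end{theorem}

\begin{remark}
  (1) Suppose that $f$ is \emph{normal}, so that one root generates
  the splitting field. Then, for all but finitely many $p$, the number
  of roots modulo $p$ is $0$ or $n$. The theorem therefore accounts
  for all the roots to prime moduli, and proves both conjectures
  of~\cite{ks} for $f$. The joint distribution of the powers of a root
  is the subject of a question of Hrushovski~\cite[Conjecture
  4.1]{hrushovski}.
  \par
  (2) Whether or not $f$ is normal, the qualitative form of the
  conclusion is a conjecture of Kitaoka~\cite[Conjecture 5]{kitaoka}.
  \par
  (3) We do not reach the general conjecture. We prove nothing when
  $G$ has an element of order at least $4$, nor about the primes at
  which $f$ has a root without splitting. The obstacles are described
  in Section~\ref{sec-remarks}.
\end{remark}

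Theorem~\ref{thm1} is a special case of a statement about number
fields. Let $K\ne\Qq$ be a finite Galois extension of $\Qq$, with
group $G$ and ring of integers $\cO$. Given $\xi\in\cO$ and a prime
ideal $\fp$ above a totally split prime $p$, let $\xi_\fp\in\Zz/p\Zz$
be the residue of $\xi$ modulo $\fp$. We write $|\xi|$ for the largest
absolute value of the coordinates of $\xi$ in a fixed basis of $\cO$,
and $e(z)=e^{2\pi iz}$.

\begin{theorem}\label{thm2}
  Suppose that \textup{Assumption~\ref{ass}} holds, and let $\fp$ run
  over the prime ideals of $K$ above the totally split primes
  $p\le x$. There exists $\delta=\delta(K)>0$ with the following
  properties.
  \par
  \emph{(1)} Uniformly for $\xi\in\cO\setminus\Zz$ with
  $|\xi|\le x^{\delta}$, we have
  $$
  \sum_{\fp}e\Big(\frac{\xi_\fp}{p}\Big)\ll_K x^{1-\delta}.
  $$
  \par
  \emph{(2)} If $\xi_1,\ldots,\xi_r\in\cO$ are fixed and
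  $1,\xi_1,\ldots,\xi_r$ are linearly independent over $\Qq$, then the
  points $(\xi_{1,\fp}/p,\ldots,\xi_{r,\fp}/p)$ have discrepancy
  $\ll x^{-\delta/2}$ for large $x$.
\end{theorem}

We now describe the proof. When an ideal is generated by $m+t\gamma$,
with $m,\gamma\in\cO$ fixed and $t\in\Zz$, the phase attached to it is
essentially a rational function of $t$ modulo the discriminant of the
polynomial $\Nm(m+t\gamma)$. The resulting exponential sums are very
short compared with their modulus. For $X^3+2$ they were met by
Hooley~\cite{hooley3}, who assumed a bound for them, and by
Heath-Brown~\cite{hb-factor}, who restricted to moduli that factor
well and applied the $q$-analogue of van der Corput's method. Such
parametrizations have been developed further by Welsh~\cite{welsh}
and, in work on large prime factors of polynomial values, by Dartyge
and Maynard~\cite{dm} and by Lee~\cite{lee}. Lee obtains cancellation
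in every degree, for moduli that are products of many primes of
prescribed sizes.

To reach prime moduli, we make two changes. Firstly, a combinatorial
identity for primes leads to sums over products $m_1\cdots m_k$, and
we move \emph{all} the factors at once, along a line $m+t\gamma$ in
$\cO^k$. Thus no large factor has to be held fixed and absorbed into
the modulus. Secondly, we show that the lines whose discriminant has
only small prime factors cover almost all of a large box in $\cO^k$
evenly, so that nothing is lost by summing along these lines alone.

This covering property is the heart of the paper. The discriminant is
a product of many norms of linear forms in $m$, and its degree is in
general far larger than the number of variables. Under
Assumption~\ref{ass}, the kernels of these linear forms are dilates of
distinct \emph{maximal} subalgebras of $K^k$. This allows us to
separate the forms by choosing $\gamma$ at random and concatenating
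box norms. For each form we then need a weight which is supported on
friable (that is, smooth) values, and which box norms cannot
distinguish from the constant~$1$. An element of order $3$ gives an
incomplete norm form, and there we use a bilinear argument inspired by
Heath-Brown's work on the primes $x^3+2y^3$~\cite{hb-primes}. Friable
values of a single binary cubic form over $\Qq$ were counted by
Lachand~\cite{lachand}, but we need much more uniformity than such a
count provides. We use neither automorphic forms nor the inverse
theorem for the Gowers norms.

\subsection*{Outline of the paper}

Section~\ref{sec-examples} gives examples. Section~\ref{sec-prelim}
collects three applications of the Cauchy--Schwarz inequality, and the
friable weights are built in Section~\ref{sec-weights}. The covering
by lines (Proposition~\ref{pr-lines}) is established in
Section~\ref{sec-main}. In Section~\ref{sec-weyl} we estimate Weyl
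sums along these lines, and the theorems are deduced in
Section~\ref{sec-proof}. We close with some remarks on other Galois
groups.

\section{Examples}\label{sec-examples}

\subsection{Normal polynomials}

\begin{example}
  A compositum of cyclic cubic fields has group $(\Zz/3\Zz)^r$, and
  all its subfields are Galois. So the conjecture for prime moduli
  holds for the minimal polynomial of any irrational integer of such a
  field. Examples are $X^3-3X+1$ and the minimal polynomial of
  $$
  2\cos\frac{2\pi}{7}+2\cos\frac{2\pi}{9},
  $$
  which has degree $9$. The same applies to composita of quadratic
  fields. By the Scholz--Reichardt theorem, every finite group of
  exponent $3$ is a Galois group over $\Qq$, so there are also
  non-abelian examples of degree $3^r$ for each $r\ge3$.
\end{example}

\subsection{Joint distribution}

\begin{example}
  The polynomial $X^4+8X+12$ has Galois group $A_4$. This group is
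  doubly transitive, so $1$ and any three of the roots are linearly
  independent over $\Qq$. If the polynomial splits modulo a large
  prime $p$, then its four roots in $\{0,\ldots,p-1\}$ add up to $p$,
  $2p$ or $3p$. By Theorem~\ref{thm2}, (2), these cases have relative
  densities $\frac16$, $\frac23$ and $\frac16$, the volumes of the
  three pieces into which the planes $x_1+x_2+x_3\in\Zz$ cut the unit
  cube. These are the values predicted in~\cite{kitaoka}.
\end{example}

\begin{example}
  Let $q_1,\ldots,q_r$ be distinct primes. The splitting field of
  $\prod(X^3-q_i)$ has group $(\Zz/3\Zz)^r\rtimes\Zz/2\Zz$, in which
  every element outside $(\Zz/3\Zz)^r$ has order $2$. Hence the points
  $(a_1/p,\ldots,a_r/p)$, where $p\equiv1\mods 3$ and
  $a_i^3\equiv q_i\mods p$ for each $i$, are equidistributed in
  $(\Rr/\Zz)^r$.
\end{example}

\section{Preliminaries}\label{sec-prelim}

The field $K$ is fixed, of degree $d\ge2$, and $\Nm$ denotes the
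absolute value of the norm from $K$ to $\Qq$. Implied constants may
depend on $K$ and on all parameters that are said to be fixed. We
write $\Ee$ for an average or an expectation, and
$[H]=\{1,\ldots,\lfloor H\rfloor\}$. All random objects take finitely
many values. In a fixed lattice, $|y|$ is the sup norm with respect to
a fixed basis. An element of a number field \emph{has size} $A$ if all
its complex conjugates have modulus $\asymp A$. An element of $\cO$ is
called \emph{$Z$-friable} if it is non-zero and every prime
\emph{power} dividing its norm is at most $Z$.

We use two standard facts about a fixed number field. The successive
minima of a non-zero ideal are all of the same order of magnitude. A
non-zero integer $y$ with $|y|\le X^{O(1)}$ has $X^{o(1)}$ ideal
divisors, and $X^{o(1)}$ divisors $a$ with $|a|\le X^{O(1)}$.

For a function $g$ on an abelian group, put
$\Delta_{a,b}g(y)=g(y+a)\overline{g(y+b)}$. If $|f_j|\le1$ and $f_j$
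is invariant under translation by $e_j$, then $s$ applications of the
Cauchy--Schwarz inequality give, for every $y$,
\begin{equation}\label{eq-cs}
  \Big|\Ee_{h\in[H]^s}(gf_1\cdots f_s)(y+h_1e_1+\cdots+h_se_s)\Big|^{2^s}
  \le\Ee_{h,h'\in[H]^s}\Delta_{h_1e_1,h_1'e_1}\cdots\Delta_{h_se_s,h_s'e_s}g(y).
\end{equation}

\subsection{Correlations}

A function $D$ on a finite-dimensional real vector space is a
\emph{correlation of length $r$} if
$$
D(y)=\int_{(\Rr/\Zz)^N}\prod_{j=1}^rF_j(x+P_j(y))\,dx,
$$
where $N$ is arbitrary, the $F_j$ are measurable with $|F_j|\le1$, and
the $P_j$ are polynomial maps to $\Rr^N$ of degree at most $2$. It is
\emph{linear} if the $P_j$ have degree at most $1$.

A product of correlations is a correlation, and the lengths add.
Composing a correlation with an affine map, or a linear correlation
with a map of degree $2$, gives a correlation. A character is a linear
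correlation of length $2$. This will let us absorb two kinds of
conditions. The indicator function of a subgroup of finite index of a
lattice is an average of characters. On the lattice points $|y|\le M$,
the indicator function of a box is a combination of characters with
coefficients of total mass $(\log M)^{O(1)}$.

The next lemma is an instance of Bergelson's PET
induction~\cite{bergelson}. It is a quantitative form of the
anti-uniformity of correlation sequences used by
Frantzikinakis~\cite{frantzikinakis}.

\begin{lemma}\label{lm-pet}
  For each $r\ge1$ there exists $s\ge1$ such that, if $g\colon\Zz\to\Cc$
  satisfies $|g|\le1$, if $D$ is a correlation of length $r$ on $\Rr$,
  and if $1\le H\le T$, then
  $$
  \Big|\Ee_{t\in[T]}g(t)D(t)\Big|^{2^s}\ll_r
  \Ee_{h,h'\in[H]^s}\Big|\Ee_{t\in[T]}\Delta_{h_1,h_1'}\cdots\Delta_{h_s,h_s'}g(t)\Big|+\frac HT.
  $$
\end{lemma}

\begin{proof}
  We keep the $P_j$ sorted into classes, so that members of the same
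  class have the same coefficient of $t^2$. Initially the classes are
  singletons. Let $P_1$ lie in the first non-empty class. After the
  change of variable $x\mapsto x-P_1(t)$ we have $P_1=0$, and the
  other members of its class are affine. Replace $t$ by $t+h$, average
  over $h\in[H]$, and remove $F_1(x)$ by the Cauchy--Schwarz
  inequality in $(x,t)$. The square of our average is then
  $$
  \ll \frac HT+\Ee_{h,h'\in[H]}\Big|\Ee_{t\in[T]}\Delta_{h,h'}g(t)
  \int\prod_{j\ge2}F_j(x+P_j(t+h))\overline{F_j(x+P_j(t+h'))}\,dx\Big|.
  $$
  When $P_j$ is affine, its two factors merge into one function of
  $x+P_j(t)$. So the first class loses a member, and the later classes
  double. After a number of steps depending only on $r$, all classes
  are empty.
\end{proof}

\subsection{Concatenation of box norms}

Let $g$ be a function on a finite abelian group with $|g|\le1$. Given
probability measures $\mu_1,\ldots,\mu_s$ on the group, with $s\ge1$,
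define
$$
\square(g;\mu_1,\ldots,\mu_s)=\Ee_y\ \Ee_{a_j,b_j\sim\mu_j}
\Delta_{a_1,b_1}\cdots\Delta_{a_s,b_s}g(y)\in[0,1].
$$
This depends only on the laws $\mu_j^-$ of the differences $a_j-b_j$.
Concatenation was introduced by Tao and Ziegler~\cite{tz} and made
quantitative by Peluse and Prendiville~\cite{pp}. The following form
and its proof are essentially those of Kuca~\cite{kuca} and of
Kravitz, Kuca and Leng~\cite{kkl}.

\begin{lemma}\label{lm-concat}
  Let $s\ge1$, and let $t$ be a power of $2$. There exist $S$ and $C$,
  depending only on $s$ and $t$, with the following property. For any
  random tuple $(\mu_1,\ldots,\mu_s)$ of measures there is a random
  tuple $(\nu_1,\ldots,\nu_S)$, each entry of which is distributed as
  the convolution of $t$ independent copies of one of the $\mu_j$,
  such that
  $$
  \big(\Ee\square(g;\mu_1,\ldots,\mu_s)\big)^C\le\Ee\square(g;\nu_1,\ldots,\nu_S).
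  $$
\end{lemma}

\begin{proof}
  Let $(\mu,\rho)=(\mu,\rho_1,\ldots,\rho_r)$ be a random tuple, let
  $(\mu',\rho')$ be an independent copy, and let $\tau$ be a fixed
  tuple of measures. We claim that
  \begin{equation}\label{eq-step}
    \big(\Ee\square(g;\mu,\rho,\tau)\big)^{2^{2r+1}}
    \le\Ee\square(g;\mu*\mu',\rho,\rho',\tau).
  \end{equation}
  By differencing $g$ along $\tau$ and using H\"older's inequality, we
  may assume that $\tau$ is empty. Write
  $$
  \square(g;\mu,\rho)=\Ee_yg(y)\Ee_{a\sim\mu^-}\overline{g(y+a)}\,D_{a,\rho}(y),
  $$
  where $D_{a,\rho}(y)$ is an average, over $c_j\sim\rho_j^-$, of a
  product of functions bounded by $1$ evaluated at the points
  $y+\omega\cdot c$, for $\omega\in\{0,1\}^r\setminus\{0\}$. The
  Cauchy--Schwarz inequality in $y$ gives
  $$
  \big(\Ee\square(g;\mu,\rho)\big)^2\le\Ee\ \Ee_{a,a'}\Ee_y
  \Delta_{a',a}g(y)\,D_{a,\rho}(y)\overline{D_{a',\rho'}(y)}.
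  $$
  Here $a'-a$ has law $(\mu*\mu')^-$, so this is~\eqref{eq-step} if
  $r=0$. If $r\ge1$, the Gowers--Cauchy--Schwarz inequality bounds the
  average over $y$ by $\square(\Delta_{a',a}g;\rho,\rho')^{1/2^{2r}}$,
  and~\eqref{eq-step} follows from H\"older's inequality.

  It suffices to prove the lemma for $t=2$, and then to iterate. View
  $\mu_j=\mu_j(i)$ as a function of a random sample $i$. We consider
  tuples that depend on several independent samples, and whose entries
  are either \emph{single}, of the form $\mu_j(i)$, or \emph{double},
  of the form $\mu_j(i)*\mu_j(i')$ for two different samples. Choose a
  single entry $\mu=\mu_j(i)$. Let $\rho$ consist of the other entries
  that involve $i$, and $\tau$ of the rest. Apply~\eqref{eq-step} with
  all samples except $i$ held fixed, and average over those by
  H\"older's inequality. In the new tuple, both $i$ and its copy occur
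  in one single entry fewer than $i$ did before. After $2^s-1$ steps,
  all entries are double.
\end{proof}

\subsection{The $q$-analogue of van der Corput's method}

We need only a crude form of the estimate of
Heath-Brown~\cite{hb-factor}.

\begin{lemma}\label{lm-vdc}
  Fix $J\ge1$. Let $p\le T^{1/4}$ be prime, and let $a,b$ be integers
  with $p\nmid b$. Put $g(t)=e(b\,\overline{(t-a)}/p)$, where the bar
  denotes the inverse modulo $p$, and $g(t)=0$ if $p\mid t-a$. Let
  $f_1,\ldots,f_J$ be functions on $\Zz$ with $|f_j|\le1$, having
  periods $q_j\le T^{1/2}$ coprime to $p$. Then
  $$
  \Ee_{t\in[T]}(gf_1\cdots f_J)(t)\ll p^{-1/2^{J+1}}.
  $$
\end{lemma}

\begin{proof}
  Shift $t$ by $\sum h_jq_j$, where $h\in[p]^J$, with an error
  $O(1/p)$, and apply~\eqref{eq-cs}. For all but a proportion $O(1/p)$
  of the pairs $(h,h')$, the $2^J$ shifts that occur are distinct
  modulo $p$. The differenced phase then has $2^J$ simple poles, and
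  its average over $t\in[T]$ is $\ll p^{-1/2}$ by Weil's bound.
\end{proof}

\section{Friable weights}\label{sec-weights}

In this section, $V$ is a lattice of one of the following two kinds,
and $n$ is its rank.
\begin{itemize}
\item[(I)] $V=\cO_E$ is the ring of integers of a subfield $E$ of $K$.
\item[(II)] $V=\{y\in\cO: \Tr_{K/F}y=0\}$, where $F$ is the fixed field
  of an element $\sigma\in G$ of order~$3$. Here $n=2d/3$, and we put
  $E=K$.
\end{itemize}

\begin{proposition}\label{pr-weight}
  Fix $r\ge1$ and $\eps>0$. There exists $c>0$ such that, for all
  large $Y$, there is a function $W\colon V\to[0,Y^{o(1)}]$ with the
  following properties.
  \par
  \emph{(1)} If $W(y)\ne0$, then $|y|\le Y$, the element $y$ is
  $Y^\eps$-friable, and $\Nm y$ has a prime factor $p>Y^c$ which is
  totally split in $K$.
  \par
  \emph{(2)} For every linear correlation $D$ of length $r$ on
  $V\otimes\Rr$, we have
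  $$
  \sum_{\substack{y\in V\\ |y|\le Y}}(W(y)-1)D(y)\ll Y^{n-c}.
  $$
  In case \emph{(I)}, this holds for all correlations of length $r$.
\end{proposition}

\subsection{Inserting prime factors one at a time}

By the Chebotarev density theorem, $\gg P/\log P$ primes
$p\in(P,2P]$ split totally in the Hilbert class field of $K$. For each
of them, choose a prime element $\pi\in\cO_E$ of size $P^{1/[E:\Qq]}$
whose norm from $E$ to $\Qq$ is $\pm p$, and write $p=p_\pi$. Given a
fixed $J\ge1$, divide these elements into disjoint sets
$\cP_1,\ldots,\cP_J$ of nearly equal cardinality. For $y\ne0$ put
$$
w_j(y)=\Ee_{\pi\in\cP_j}p_\pi\one_{\pi\mid y},\qquad
W_{P,J}(y)=w_1(y)\cdots w_J(y),
$$
and let these functions vanish at $0$. If $P$ is at least a fixed
power of $Y$ and $|y|\ll Y$, then $y$ has $O(1)$ divisors in $\cP_j$,
so that $w_j(y)\ll\log Y$.

\begin{lemma}\label{lm-insert}
  There exist an integer $C_0$ and $c_0>0$, depending only on $d$ and
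  $r$, with the following property. Fix $\theta>0$ and $J\ge1$, put
  $P=Y^\theta$, and suppose that $P^{J+C_0}\le Y^n$. Then for every
  correlation $D$ of length $r$ we have
  $$
  \sum_{\substack{y\in V\\ |y|\le Y}}(W_{P,J}(y)-1)D(y)\ll Y^nP^{-c_0}.
  $$
\end{lemma}

\begin{proof}
  Let $s$ be as in Lemma~\ref{lm-pet}, and put $T=P^{2^{s+1}+1}$. By
  telescoping, it suffices to bound, for each $j\le J$, the sum
  \begin{equation}\label{eq-tele}
    \sum_{0<|y|\le Y}(w_1\cdots w_{j-1})(y)(w_j(y)-1)D(y)
    =\Ee_a\,[V:\Lambda_a]\sum_{\substack{y\in\Lambda_a\\0<|y|\le Y}}(w_j(y)-1)D(y).
  \end{equation}
  Here $a=\pi_1\cdots\pi_{j-1}$ with $\pi_i\in\cP_i$, and
  $\Lambda_a=V\cap a\cO_E$. The index $[V:\Lambda_a]$ is
  $p_{\pi_1}\cdots p_{\pi_{j-1}}$, because a fixed non-zero element of
  $V$ generates the cyclic group $\cO_E/a\cO_E$. It is
  $\asymp\lambda^n$, where $\lambda=P^{(j-1)/n}$.

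  We first discard the lattices with an unusually short vector. For
  $S\ge1$, the proportion of $a$ for which $\Lambda_a$ has a non-zero
  vector with $|y|\le\lambda/S$ is
  $$
  \ll\lambda^{-n}\sum_{0<|y|\le\lambda/S}(w_1\cdots w_{j-1})(y)\ll Y^{o(1)}S^{-n}.
  $$
  If the first minimum is $\asymp\lambda/S$, the number of points of
  $\Lambda_a$ with $|y|\le Y$ is
  $$
  \ll(Y/\lambda)^n+(YS/\lambda)^{n-1}\ll(Y/\lambda)^nS^{n-1}.
  $$
  Summing over dyadic $S\ge P$, we see that the lattices with first
  minimum below $\lambda/P$ contribute $\ll Y^{n+o(1)}/P$
  to~\eqref{eq-tele}. By Minkowski's second theorem, each remaining
  lattice $\Lambda=\Lambda_a$ has a basis of vectors of length
  $\ll\lambda P^{n-1}$. This is at most $Y/T^2$ if $C_0$ is large
  enough.

  Let $v$ be one of these basis vectors. It is divisible by $O(1)$
  elements $\pi\in\cP_j$. For each of them, $\Lambda\cap\pi\cO_E$ has
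  index $p_\pi$ in $\Lambda$ and contains $p_\pi\Lambda$, so it has
  $\ll(Y/\lambda)^n/P$ points with $|y|\le Y$. With an error
  $\ll(Y/\lambda)^n/|\cP_j|$ in the inner sum of~\eqref{eq-tele}, we
  may therefore drop the terms $p_\pi\one_{\pi\mid y}-1$ with
  $\pi\mid v$ from $w_j(y)-1$. Next replace $y$ by $y+tv$ and average
  over $t\in[T]$, discarding the $O(T)$ points $y$ for which $y+tv=0$
  for some $t\in[2T]$. This costs $\ll Y^{o(1)}(Y/\lambda)^n/T$. We are
  left with the averages $\Ee_{t\in[T]}g(t)D(y+tv)$, where
  $$
  g(t)=\frac1{|\cP_j|}\sum_{\substack{\pi\in\cP_j\\ \pi\nmid v}}
  \big(p_\pi\one_{t\equiv t_\pi\mods{p_\pi}}-1\big)
  $$
  for some residues $t_\pi$, and $g(t)\ll\log Y$ on $[2T]$.

  Apply Lemma~\ref{lm-pet} with $H=P^{1/2}$, to $g$ restricted to
  $[2T]$ and normalized. For all but a proportion $O(1/H)$ of the
  pairs $(h,h')$, the $2^s$ shifts are distinct, hence distinct modulo
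  each $p_\pi$. Expand the product of the $2^s$ shifted copies of $g$
  as a sum over $2^s$-tuples of primes. By our choice of $T$, the
  average of each term over $[T]$ differs from its mean over a full
  period by $O(1/P)$. By the Chinese Remainder Theorem, this mean is
  $O(1)$, and it vanishes if some prime occurs exactly once. Only a
  proportion $O(1/|\cP_j|)$ of the tuples contain a repetition. Hence
  $$
  \Ee_{t\in[T]}g(t)D(y+tv)\ll P^{-1/2^{s+1}}\log Y,
  $$
  and the lemma follows with $c_0=2^{-s-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\emph{\ref{pr-weight}} in case \emph{(I)}]
  Take $\theta$ small, $J=\lfloor n/\theta\rfloor-C_0$, and let $W$ be
  the restriction of $W_{P,J}$ to $|y|\le Y$. If $W(y)\ne0$, the norm
  of $y$ from $E$ to $\Qq$ is a product of $J$ distinct primes in
  $(P,2P]$ and of an integer $\ll Y^n/P^J\le P^{C_0+1}$. So $y$ is
  $Y^\eps$-friable if $\theta d(C_0+3)\le\eps$. Part (2) is
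  Lemma~\ref{lm-insert}.
\end{proof}

\subsection{Elements of trace zero}

In case (II) the norm of $y$ is about $Y^{3n/2}$, so
Lemma~\ref{lm-insert} accounts for just under two thirds of it. We
make the remaining factor friable by a bilinear argument. Write
$\Tr=\Tr_{K/F}$, and for $b,b'\in K$ put
$$
b\times b'=\sigma(b)\sigma^2(b')-\sigma^2(b)\sigma(b').
$$
Then $\Tr(b''(b\times b'))$ is the determinant formed from the
conjugates of $b''$, $b$, $b'$ over $F$. Thus, if $b$ and $b'$ are
linearly independent over $F$, the element $b\times b'$ spans the
$F$-line of solutions $a$ to $\Tr(ab)=\Tr(ab')=0$. The use of this
cross product after Cauchy's inequality is taken
from~\cite{hb-primes}.

\begin{lemma}\label{lm-tail}
  Let $1\le Z\le B$. The number of pairs $b,b'\in\cO$ with
  $|b|,|b'|\ll B$ such that $b\times b'\in\fe\cO$ for some ideal $\fe$
  of $\cO_F$ of index greater than $Z$ is $\ll B^{2d+o(1)}Z^{-1/3}$.
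\end{lemma}

\begin{proof}
  Choose an $F$-basis of $K$ in which $\cO\subset\cO_F^3$. The
  $2\times2$ minors of $(b,b')$ are the coordinates of $b\times b'$ in
  another fixed basis, so they all lie in an ideal of index $\gg Z$,
  which we again call $\fe$. Let the six coordinates $b_i$, $b_i'$
  range independently over a box in $\cO_F$ with side $\asymp B$.
  Outside a proportion $O(1/B)$ of the choices, both $b_1$ and
  $b_1b_2'-b_2b_1'$ are non-zero. By the divisor bound, outside a
  further proportion $B^{o(1)}Z^{-1/3}$ the ideals $(b_1,b_2)$ and
  $(b_1,b_1')$ have index at most $Z^{1/3}$.

  Fix such $b_1,b_2,b_1',b_2'$. There are $B^{o(1)}$ possibilities for
  $\fe$. The ideal $\fe+(b_1)$ contains $b_1$ and $b_2b_1'$, so its
  index is at most $Z^{2/3}$. Given $b_3$, the condition
  $b_1b_3'-b_3b_1'\in\fe$ therefore confines $b_3'$ to one class
  modulo an ideal of index $\gg Z^{1/3}$.
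\end{proof}

\begin{proof}[Proof of Proposition~\emph{\ref{pr-weight}} in case \emph{(II)}]
  Let $\kappa>0$ be small, to be chosen below, and put
  $$
  A=Y^{2/3-\kappa},\qquad B=Y^{1/3+\kappa}.
  $$
  Let $W_2=W_{P_2,J_2}$ be the function used in case (I) for the
  lattice $\cO$, with $2r+6$ and $\eps/2$ in place of $r$ and $\eps$,
  and with a large constant multiple $B'$ of $B$ in place of $Y$. Put
  $g(b)=W_2(b)-1$ for $0<|b|\le B'$, and $g(b)=0$ otherwise. Then
  \begin{equation}\label{eq-g}
    \sum_{b\in\cO}g(b)D'(b)\ll B^dY^{-c_1}
  \end{equation}
  for every correlation $D'$ of length $2r+6$, where $0<c_1\le1/10$
  does not depend on $\kappa$. We now take $\kappa=c_1/(12d)$.

  Let $W_1=W_{P_1,J_1}$, where $P_1^{J_1}=A^d=Y^{n-\kappa d}$ and
  $J_1$ is so large that $P_1^{C_0}\le Y^{\kappa d}$ and $2P_1<P_2$.
  We define $W$ to be the restriction of $W_1W_2$ to the $y\in V$ with
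  $|y|\le Y$. If $W(y)\ne0$, then $y=ab$, where
  $a=\pi_1\cdots\pi_{J_1}$ has size $A$, where $|b|\le B'$, and where
  $W_2(b)=W_2(y)\ne0$. This gives~(1).

  Lemma~\ref{lm-insert} applies to $W_1$ on $V$. To prove (2), it
  remains to bound
  $$
  \Sigma=\sum_{|y|\le Y}W_1(y)(W_2(y)-1)D(y)\ll Y^{o(1)}\sum_a
  \Big|\sum_{\substack{\Tr(ab)=0\\|ab|\le Y}}g(b)D(ab)\Big|.
  $$
  We remove the condition $|ab|\le Y$ by characters, which increases
  the length of $D$ to $r+2$, and we extend $D$ to $K\otimes\Rr$ by a
  linear projection. Each $a$ has squarefree norm, so it is
  \emph{primitive}, in the sense that it is divisible by no proper
  ideal of $\cO_F$. The elements $a$ lie in $O(1)$ boxes, all of whose
  points have size $A$. For one such box $\cB\subset\cO$, we get
  $$
  |\Sigma|^2\ll Y^{n-\kappa d+o(1)}\cT,\qquad
  \cT=\sum_{\substack{a\in\cB\\ a\text{ primitive}}}
  \Big|\sum_{\Tr(ab)=0}g(b)D(ab)\Big|^2.
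  $$
  It is enough to show that $\cT\ll Y^{n+o(1)}$.

  Open the square, with variables $b$ and $b'$. If $b'/b\in F$, then
  $y=ab$ and $y'=ab'$ are non-zero elements of $V$, of length $\ll Y$,
  that are proportional over $F$. In $F$-coordinates this reads
  $y_1y_2'=y_2y_1'$, which has $\ll Y^{n+o(1)}$ solutions by the
  divisor bound. Since $a$ divides $y$, these terms contribute
  $\ll Y^{n+o(1)}$.

  The other terms are those with $b\times b'=qa$ for some
  $q\in F^\times$. As $a$ is primitive and has size $A$, we have
  $q\in\cO_F$ and $|q|\ll B^2/A=Y^{3\kappa}$. So there are
  $\ll Y^{\kappa d}$ values of $q$. Detecting primitivity by the
  M\"obius function of $F$, we find that a given $q$ contributes
  $$
  \sum_{\fe}\mu(\fe)\sum_{b\times b'\in q\fe\cO}g(b)g(b')\,
  \one_{\cB}(a)D(ab)\overline{D(ab')},\qquad a=\frac{b\times b'}{q}.
  $$
  Put $Z=Y^{9\kappa d}$. By Lemma~\ref{lm-tail} and the divisor bound,
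  the ideals $\fe$ of index greater than $Z$ contribute
  $\ll B^{2d+o(1)}Z^{-1/3}$. For each other $\fe$, fix $b'$. The
  condition $b\times b'\in q\fe\cO$ restricts $b$ to a subgroup of
  finite index, and $a$ is a linear function of $b$. So this condition
  and the factor $\one_\cB(a)$ may be replaced by a character of $b$,
  at the cost of a factor $Y^{o(1)}$. Moreover $ab$ and $ab'$ are
  polynomials in $b$ of degree at most $2$, and $D$ is linear. Hence
  \eqref{eq-g} applies to the sum over $b$. Since
  $B^{2d}=Y^{n+2\kappa d}$, we conclude that
  $$
  \cT\ll Y^{n+o(1)}+Y^{n+3\kappa d+o(1)}\big(ZY^{-c_1}+Z^{-1/3}\big)
  \ll Y^{n+o(1)},
  $$
  as required.
\end{proof}

\section{The main technical result}\label{sec-main}

For $m,\gamma\in\cO^k$, define
\begin{equation}\label{eq-disc}
  R_i=\prod_{(j,\sigma)\ne(i,1)}\big(\gamma_i\sigma(m_j)-m_i\sigma(\gamma_j)\big),
  \qquad Q(m,\gamma)=\Nm(R_1\cdots R_k),
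\end{equation}
where $1\le j\le k$ and $\sigma\in G$. Up to sign, $Q(m,\gamma)$ is the
discriminant of the polynomial
$$
\Phi(t)=\prod_{i=1}^k\prod_{\sigma\in G}\sigma(m_i+t\gamma_i)\in\Zz[t],
$$
whose roots are $a_{i,\sigma}=-\sigma(m_i/\gamma_i)$. It does not
change when $m$ is replaced by $m+\gamma$.

\begin{proposition}\label{pr-lines}
  Suppose that \textup{Assumption~\ref{ass}} holds. Fix $k\ge1$,
  $0<\eta<1$, $0<\eps<\eta/2$ and $\sigma_0\in G\setminus\{1\}$. There
  exists $c>0$ with the following property. Let $X$ be large, let
  $L_1,\ldots,L_k\in[X^\eta,X]$, and put
  $$
  H=X^{\eta/4},\qquad\cB=\{m\in\cO^k: |m_i|\le L_i\text{ for all }i\}.
  $$
  Then there is a random pair $(\gamma,W)$, where $\gamma\in\cO^k$ has
  coordinates $\gamma_i$ of size $L_i/H$, and
  $W\colon\cO^k\to[0,X^{o(1)}]$ is invariant under translation by
  $\gamma$, such that the following hold.
  \par
  \emph{(1)} We have
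  $$
  \Ee_{m\in\cB}\big|\Ee W(m)-1\big|\ll X^{-c}.
  $$
  \par
  \emph{(2)} If $W(m)\ne0$, then $Q(m,\gamma)\neq0$ and every prime
  power dividing it is at most $X^\eps$. Moreover there is a totally
  split prime $p>X^c$ such that
  $$
  p\mid\Nm\big(\gamma_1\sigma_0(m_1)-m_1\sigma_0(\gamma_1)\big),\qquad
  p^3\nmid Q(m,\gamma),\qquad p\nmid\Nm(\gamma_1\cdots\gamma_k).
  $$
\end{proposition}

In the proof, $C$ denotes various constants that depend only on $d$,
$k$ and $\eta$. We let $\eps'$ be a sufficiently small fixed multiple
of $\eps$. We put $U=\lfloor X^\upsilon\rfloor$, where $\upsilon>0$ is
fixed last, and is sufficiently small in terms of all other
parameters.

\subsection{Construction of the lines}

Let $\cL$ be the set of triples $\ell=(i,j,\sigma)$ in which either
$i<j$ and $\sigma\in G$, or $i=j$ and $\sigma$ is a chosen generator of
one of the non-trivial cyclic subgroups of $G$. Put $s=|\cL|$. The
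factors of~\eqref{eq-disc} indexed by $(i,j,\sigma)$ and
$(j,i,\sigma^{-1})$ have the same norm. So by Assumption~\ref{ass},
every factor has the same norm as one indexed by an element of $\cL$.

To $\ell\in\cL$ we attach the $\Qq$-algebra
$$
B_\ell=\{\omega\in K^k:\omega_i=\sigma(\omega_j)\}.
$$
These are distinct, and they are maximal subalgebras of $K^k$. Indeed,
an algebra containing $B_\ell$ corresponds to an algebra between $K$
and $K\times K$ if $i<j$, and to one between the fixed field of
$\sigma$ and $K$ if $i=j$. In both cases the relative degree is prime.
It follows that
\begin{equation}\label{eq-span}
  \text{if }\ell\ne\ell',\text{ the products }uz\text{ with }u\in B_\ell
  \text{ and }z\in B_{\ell'}\text{ span }K^k\text{ over }\Qq.
\end{equation}

By a \emph{random element} of a subalgebra $B\subset K^k$, we mean one
chosen uniformly among the $u\in B\cap\cO^k$ all of whose coordinates
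have all their conjugates within $U/2$ of $U$. By the Schwartz--Zippel
lemma, a non-zero polynomial of bounded degree in boundedly many
independent random elements vanishes with probability $O(1/U)$. Take
independent random elements $u_0\in K^k$ and $u_\ell\in B_\ell$, and
put
$$
\beta=u_0\prod_{\ell\in\cL}u_\ell,\qquad\beta^\ell=\beta/u_\ell.
$$

Next let $v_i\asymp L_i/(HU^{s+1})$ be a product of $J$ independent
random primes, where $J$ is fixed and large in terms of $\eps'$. Each
of these primes is drawn uniformly from a set containing a positive
proportion of the primes in $(P_i,2P_i]$, where
$P_i^J=L_i/(HU^{s+1})$. We take the $kJ$ sets to be disjoint, and to
contain no totally split prime. The $v_i$ are then squarefree,
pairwise coprime, and coprime to the norms of the coordinates of
$\beta$. We define
$$
\gamma=(v_1\beta_1,\ldots,v_k\beta_k).
$$
Each $\gamma_i$ has size $L_i/H$ and is $X^{\eps'}$-friable.

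For $\ell=(i,j,\sigma)$, let $v_\ell$ be the least common multiple of
$v_i$ and $v_j$. It takes each of its values with probability
$\ll X^{o(1)}/v_\ell$. Consider the linear map
\begin{equation}\label{eq-lambda}
  \lambda_\ell(m)=v_\ell\Nm(\beta_i^\ell\beta_j^\ell)
  \Big(\frac{m_i}{v_i\beta_i^\ell}-\sigma\Big(\frac{m_j}{v_j\beta_j^\ell}\Big)\Big).
\end{equation}
It sends $\cO^k$ into $\cO$, and if $i=j$ its values have trace zero
over the fixed field of $\sigma$. If $i=j$ and $\sigma$ has order $2$,
we multiply $\lambda_\ell$ by a fixed non-zero $y_0\in\cO$ with
$\sigma(y_0)=-y_0$, so that its values lie in that fixed field. In all
cases, $\lambda_\ell$ maps $\cO^k$ onto a subgroup of finite index in a
lattice $V_\ell$ of kind (I) or (II). The point of the definition is
that \emph{$\lambda_\ell$ has kernel $\gamma B_\ell$ in $K^k$, and yet
  does not depend on $u_\ell$}.

On $\cB$ we have $|\lambda_\ell(m)|\le Y_\ell$ for a non-random number
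$Y_\ell\asymp v_\ell HU^{2ds+1}$, and $H\le Y_\ell\le X^3$. Let $W_\ell$
be given by Proposition~\ref{pr-weight} for $V_\ell$, $Y_\ell$ and
$\eps'$, with a length $r$ that will be specified below and depends
only on $d$, $k$ and $\eta$. Let $c_1>0$ be the least of the exponents
provided by that proposition; it is independent of $\upsilon$. We put
$$
W(m)=\prod_{\ell\in\cL}W_\ell(\lambda_\ell(m)).
$$
Since $1\in B_\ell$, this is invariant under translation by $\gamma$.
We prove (1) for this function, and then modify it slightly to
obtain~(2).

\subsection{The lines cover evenly: proof of part (1)}

Let $(\gamma',W')$ be built from the same $v_i$ and from an
independent copy $\beta'$ of $\beta$. By the Cauchy--Schwarz
inequality, it suffices to bound
$\Ee\Ee_{m\in\cB}(W(m)-1)(W'(m)-1)$. We expand $W-1$ as a telescoping
sum, and divide each factor by a quantity $X^{o(1)}$ so that it is
bounded by $1$. It is then enough to show, for each $\ell\in\cL$, that
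$$
\Sigma=\Ee\Ee_{m\in\cB}g(\lambda_\ell(m))f_0(m)\prod_{\ell'\ne\ell}f_{\ell'}(m)
\ll U^{-1/C}.
$$
Here $g$ is a normalized multiple of $W_\ell-1$ restricted to
$|y|\le Y_\ell$. The other functions are random, $f_0$ is invariant
under $\gamma'$, and $f_{\ell'}$ is invariant under
$\gamma B_{\ell'}\cap\cO^k$. From now on we fix $u_0$ and the
$u_{\ell'}$ with $\ell'\ne\ell$, and prove the bound for the
conditional expectation. We write $\lambda$, $V$, $Y$ for
$\lambda_\ell$, $V_\ell$, $Y_\ell$, and $n$ for the rank of $V$.

\smallskip
\emph{Step 1: the distribution of $\lambda(m)$.} The lattice
$\Lambda=\lambda(\cO^k)$ does not depend on the $v_i$. This is clear if
$i=j$. If $i<j$, then $\lambda(m)=v_jam_i-v_ib\,\sigma(m_j)$ for certain
$a,b\in\cO$ coprime to $v_iv_j$, and $\Lambda$ is the ideal $(a,b)$. In
both cases $[V:\Lambda]\ll U^C$. We claim that for each $y\in\Lambda$,
\begin{equation}\label{eq-fibre}
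  \Ee_{m\in\cB}\one_{\lambda(m)=y}\ll[V:\Lambda]\,Y^{-n}.
\end{equation}
Indeed, since $\beta_i^\ell$ has size $U^s$, every $y'\in\Lambda$ with
$|y'|\le Y$ has a real preimage in a bounded dilate of the box defining
$\cB$. The kernel of $\lambda$ is spanned by vectors of $\cB$, namely
$\gamma$ times a fixed basis of $B_\ell\cap\cO^k$. So $y'$ also has an
integral preimage in a bounded dilate of that box. We may thus
translate the fibre of $y$ in $\cB$ so as to lie above each of these
$\asymp Y^n/[V:\Lambda]$ points $y'$. The translates are disjoint and
lie in a set of $O(|\cB|)$ points, which proves~\eqref{eq-fibre}.

\smallskip
\emph{Step 2: passage to a box norm.} Take further independent random
elements $z_{\ell'}\in B_{\ell'}$. Let $e_1,\ldots,e_s$ be the vectors
$\gamma'$ and $\gamma z_{\ell'}$, for $\ell'\ne\ell$. Their $i$-th
coordinates are $\ll L_iU/H$. Put $H'=H/U^2$. We may shift $m$ by
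$\sum h_\alpha e_\alpha$, with $h\in[H']^s$, at a cost $O(1/U)$.

Let $M\asymp Y$ be a sufficiently large multiple of $[V:\Lambda]$, and
view $g$ as a function on the finite group $\Lambda/MV$. We
apply~\eqref{eq-cs}, whose right-hand side is non-negative, and
then~\eqref{eq-fibre}. This gives
$$
|\Sigma|^{2^s}\ll\Ee\square(g;\mu_1,\ldots,\mu_s)+1/U,
$$
where $\mu_\alpha$ is the law of $h\lambda(e_\alpha)$ for $h\in[H']$.

By~\eqref{eq-lambda}, we have $\lambda(e_\alpha)=v_\ell y_\alpha$, where
$y_\alpha\in V$ is independent of the $v_i$. More precisely,
$y_\alpha$ is a fixed non-zero multiple of
$\omega_i-\sigma(\omega_j)$, with $\omega=\beta'/\beta^\ell$ or
$\omega=u_\ell z_{\ell'}$. So $y_\alpha$ is given by a polynomial map in
our random elements. The values of this map span $V\otimes\Qq$: in the
first case because $\beta'$ has a factor ranging over $K^k$, and in
the second case by~\eqref{eq-span}. Hence $n$ independent copies of
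$y_\alpha$ are linearly independent with probability $1-O(1/U)$.

\smallskip
\emph{Step 3: concatenation.} Choose a power $t$ of $2$ with
$H^{(t-d)/2}\ge X^{3d}$. It depends only on $d$ and $\eta$. By
Lemma~\ref{lm-concat}, it suffices to show that
\begin{equation}\label{eq-goal}
  \Ee\square(g;\nu_1,\ldots,\nu_S)\ll1/U,
\end{equation}
where $S$ depends only on $d$, $k$ and $\eta$. Each measure $\nu$ here
is the law of $\sum_{b\le t}h_bv^{(b)}y^{(b)}$ for $h\in[H']^t$, where
the $v^{(b)}$ and the $y^{(b)}$ are independent copies of $v_\ell$ and
of one of the $y_\alpha$. We may assume that any $n$ of the $y^{(b)}$
are linearly independent, since this fails with probability $O(1/U)$.

The maximum of $\nu^-$ is $\nu^-(0)$. The sums involved are
$\ll Y/U$, so this is the probability that
\begin{equation}\label{eq-collision}
  \sum_{b\le t}(h_b-h_b')v^{(b)}y^{(b)}=0
\end{equation}
in $V$. We bound its average over the $v^{(b)}$. The probability that
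fewer than $n$ of the differences $h_b-h_b'$ are non-zero is
$\ll H'^{\,n-t}\le Y^{-n}$. Otherwise, select $n$ indices with non-zero
difference, in one of $O(1)$ ways, and fix the remaining variables.
Then~\eqref{eq-collision} determines the $n$ non-zero integers
$(h_b-h_b')v^{(b)}$. By the divisor bound, each takes the required
value with probability $\ll X^{o(1)}/(H'v_\ell)\ll U^C/Y$. So the average
of $\nu^-(0)$ is $\ll U^CY^{-n}$. By Markov's inequality, with
probability $1-O(1/U)$ we have $\nu_\alpha^-\le U^CM^{-n}$ everywhere,
for all $\alpha\le S$.

In that event, we extend the measures by zero to $V/MV$, and write
$$
\square(g;\nu_1,\ldots,\nu_S)=\frac{[V:\Lambda]}{M^n}
\sum_{\substack{y\in V\\|y|\le Y}}g(y)\one_\Lambda(y)
\Ee_{x\in(V/MV)^S}\ \prod_{\alpha\le S}M^n\nu_\alpha^-(x_\alpha)
\prod_{\substack{\omega\in\{0,1\}^S\\ \omega\ne0}}g(y+\omega\cdot x).
$$
Each $g(y+\omega\cdot x)$ is a function of $x$, translated by $y$ in one
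coordinate. Regarding functions on $(\Zz/M\Zz)^{nS}$ as step functions
on a torus, we see that the average over $x$ is $U^{CS}$ times a
linear correlation in $y$. Also $\one_\Lambda$ is an average of
characters. We take $r=2^S+S+1$, and Proposition~\ref{pr-weight} shows
that the expression is $\ll U^CY^{-c_1}$. This is at most $1/U$ if
$\upsilon$ is small enough, which proves~\eqref{eq-goal}, and hence
part (1).

\subsection{The discriminant: proof of part (2)}

The $i$-th coordinate of $u_\ell$ is the image under $\sigma$ of its
$j$-th coordinate. So~\eqref{eq-lambda} gives
$$
\gamma_i\sigma(\gamma_j)\lambda_\ell(m)=-v_\ell\Nm(\beta_i^\ell\beta_j^\ell)\,u_{\ell,i}
\big(\gamma_i\sigma(m_j)-m_i\sigma(\gamma_j)\big),
$$
possibly with the extra factor $y_0$ on the right. Suppose that
$W(m)\ne0$. The left side is then $X^{5\eps'}$-friable for every
$\ell$, and this gives the first assertion of (2).

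Now take $\ell=(1,1,\sigma_0^{\pm1})$. By Proposition~\ref{pr-weight},
some totally split prime $p>H^{c_1}$ divides $\Nm\lambda_\ell(m)$. It
divides no $v_i$, and it exceeds the norms of $y_0$ and of the
coordinates of $\beta$. So $p$ has all the required properties, except
perhaps that $p^3\nmid Q(m,\gamma)$.

Fix $\gamma$, and let $p\in(H^{c_1},X^\eps]$ be any totally split
prime, so that $p\nmid\Nm(\gamma_1\cdots\gamma_k)$. Embed $K$ in $\Qq_p$.
As $m$ runs over $(\cO/p^2\cO)^k$, the $dk$ roots $a_{i,\sigma}\in\Zz_p$
are independent and uniform modulo $p^2$. If $p^3\mid Q(m,\gamma)$,
then two different pairs of roots are congruent modulo $p$, or one
pair is congruent modulo $p^2$. Since $p^2\le L_i$, this happens for a
proportion $O(p^{-2})$ of the $m\in\cB$. We redefine $W(m)$ to be $0$
whenever it happens for some such $p$. This keeps the invariance under
$\gamma$, and changes the left side of (1) by
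$\ll X^{o(1)}H^{-c_1}$. Proposition~\ref{pr-lines} is proved.

\section{Weyl sums along lines}\label{sec-weyl}

Call a non-zero integral ideal $\fn$ \emph{admissible} if it is coprime
to $\sigma(\fn)$ for every $\sigma\ne1$. Its prime factors then lie
above distinct totally split primes, so that
$\cO/\fn=\Zz/(\Nm\fn)\Zz$. Given $\xi\in\cO\setminus\Zz$, we put
$$
\psi(\fn)=e\Big(\frac{\nu}{\Nm\fn}\Big),\qquad\text{where }
\nu\in\Zz\text{ and }\nu\equiv\xi\mods\fn,
$$
if $\fn$ is admissible, and $\psi(\fn)=0$ for all other fractional
ideals.

\begin{proposition}\label{pr-weyl}
  Suppose that \textup{Assumption~\ref{ass}} holds, and fix $k\ge1$ and
  $0<\eta<1$. There exists $c>0$ with the following property. Let
  $|\xi|\le X^c$, and let $\fd$, $\fd'$ be integral ideals with
  distinct norms, both at most $X^c$. Let $\Psi(\fm)$ denote either
  $\psi(\fd\fm)$ or $\psi(\fd\fm)\overline{\psi(\fd'\fm)}$. Then for
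  $N_1,\ldots,N_k\in[X^\eta,X]$, and for any intervals
  $I_i\subset[N_i,2N_i]$ and $I$, we have
  $$
  \sum_{\substack{\Nm\fm_i\in I_i\\ \Nm(\fm_1\cdots\fm_k)\in I}}
  \Psi(\fm_1\cdots\fm_k)\ll N_1\cdots N_kX^{-c}.
  $$
\end{proposition}

\subsection{The phase along a line}

Let $m,\gamma\in\cO^k$ be such that $Q=Q(m,\gamma)$ and the $\gamma_i$
are non-zero. Put $\alpha(t)=\prod_i(m_i+t\gamma_i)$, which has no
rational zero since $Q\ne0$, and define
\begin{equation}\label{eq-rho}
  \rho(t)=\sum_{i,\sigma}\frac{\sigma(\xi)}{\Phi'(a_{i,\sigma})(t-a_{i,\sigma})}
  =\sum_{i=1}^k\Tr_{K/\Qq}\frac{\xi\gamma_i^{dk-1}}{R_i\,(m_i+t\gamma_i)}.
\end{equation}
Let $e_p$ be the character of $\Qq_p/\Zz_p$ normalized so that
$e(x)=\prod_pe_p(x)$ for $x\in\Qq$.

\begin{lemma}\label{lm-phase}
  Let $\fc$, $\fd$ be non-zero integral ideals, and put
  $\fn_t=\fd\fc^{-1}\alpha(t)$ and $Q_1=Q\Nm(\fc\fd)$. Let $t$ run over
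  the integers in an interval on which $\Phi$ has constant sign, and
  let $\theta=\pm\Nm\fc/\Nm\fd$ have that sign. Then
  $$
  \psi(\fn_t)=e(\theta\rho(t))\prod_{p\mid Q_1}\chi_p(t),
  $$
  where $|\chi_p|\le1$, and $\chi_p$ is periodic modulo the largest
  power of $p$ dividing $Q_1^2$. If $p\nmid\Phi(t)\Nm(\fc\fd)$, then
  $\chi_p(t)=e_p(-\theta\rho(t))$.
\end{lemma}

\begin{proof}
  By~\eqref{eq-rho}, the polynomial $Q\Phi\rho$ lies in $\Zz[t]$, and
  $\xi-\Phi\rho$ vanishes at the roots of $\alpha$. The content of
  $\alpha$ is the ideal $\prod_i(m_i,\gamma_i)$, which contains $Q$. By
  Gauss's lemma,
  \begin{equation}\label{eq-gauss}
    Q^2(\xi-\Phi\rho)=\alpha h\qquad\text{for some }h\in\cO[t].
  \end{equation}
  For every prime $p$, we define $\chi_p(t)$ according to the part of
  $\fn_t$ above $p$. If this part is not admissible, put
  $\chi_p(t)=0$. If it is trivial, put
  $\chi_p(t)=e_p(-\theta\rho(t))$. Otherwise it is a positive power of
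  a totally split prime ideal $\fp$. We then embed $K$ in $\Qq_p$ by
  means of $\fp$, and put
  $\chi_p(t)=e_p(\theta\xi/\Phi(t)-\theta\rho(t))$. Since
  $\Nm\fn_t=\Phi(t)/\theta$, the stated formula holds with the product
  taken over all primes.

  Let $p^w$ be the largest power of $p$ dividing $\Nm\fc$. In the
  second and third cases, the argument of $e_p$ has the form
  \begin{equation}\label{eq-local}
    \frac{A(t)}{Q^2(\Nm\fd)B(t)},\qquad A,B\in\Zz_p[t],\qquad p^{w+1}\nmid B(t).
  \end{equation}
  In the second case we take $B=\Phi$. In the third we
  use~\eqref{eq-gauss} and take $B=\Phi/\alpha$. Its valuation at $t$
  is the sum of the valuations of $\alpha(t)$ at the primes
  $\fp'\ne\fp$ above $p$, and these are the valuations of
  $\fc\fd^{-1}$.

  If $p\nmid Q_1$, the first case cannot occur, because a prime ideal
  that divides both $\alpha(t)$ and $\sigma(\alpha(t))$, with
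  $\sigma\neq1$, divides some $R_i$. So $\chi_p=1$
  by~\eqref{eq-local}. If $p\mid Q_1$, then the case that occurs, and
  the prime $\fp$, depend only on $t$ modulo $p^{w+1}$. The
  periodicity now follows from~\eqref{eq-local}.
\end{proof}

\subsection{Proof of Proposition~\ref{pr-weyl}}

We may restrict each $\fm_i$ to an ideal class. Write
$\fm_i=m_i\fc_i^{-1}$, where $\fc_i$ is a fixed integral ideal and
$m_i\in\fc_i$ lies in the standard fundamental cone for the units. With
$\fc=\fc_1\cdots\fc_k$, the sum becomes
$$
\sum_{m\in\cO^k\cap\Omega}F(m),\qquad
F(m)=\Psi(\fc^{-1}m_1\cdots m_k)\prod_{i}\one_{m_i\in\fc_i}.
$$
On the region $\Omega$, each $m_i$ has size $N_i^{1/d}$, and we choose
$L_i\asymp N_i^{1/d}$ with $|m_i|\le L_i$. After each $m_i$ is rescaled
by $L_i$, the boundary of $\Omega$ is covered by $O(1)$ Lipschitz images
of cubes of codimension one, with bounded Lipschitz constants.

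Choose $\sigma_0$ with $\sigma_0(\xi)\ne\xi$. Apply
Proposition~\ref{pr-lines} with $\eta/d$ in place of $\eta$ and with
$\eps=\eta/(100d)$, and let $c'$ be the exponent that it provides. We
shall take $c$ much smaller than $c'$ and $\eps$. Put $T=H^{1/2}$. We
insert the weight $W$ by part (1), and use its invariance to shift $m$
by $t\gamma$, for $t\in[T]$. The shift moves only $O(|\cB|T/H)$ points
across the boundary of $\Omega$. So our sum is
$$
\Ee\sum_{m\in\cO^k\cap\Omega}W(m)\Ee_{t\in[T]}F(m+t\gamma)
+O\big(|\cB|(X^{-c'}+X^{o(1)}T^{-1})\big).
$$
Given $\gamma$, we discard those $m$ for which a conjugate of one of
the numbers $\sigma(m_j)-m_i\sigma(\gamma_j)/\gamma_i$, with
$(j,\sigma)\ne(i,1)$, has modulus less than $1$. Distinct embeddings
are linearly independent, so each such conjugate is a linear form in
$m$ with some coefficient $\gg1$. Hence we lose only
$O(|\cB|X^{-\eta/d})$ points. It remains to save a power of $X$ in the
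average over $t$, for each other $m\in\Omega$ with $W(m)\ne0$.

For real $t\in[0,T]$, the element $m_i+t\gamma_i$ has size $L_i$. So
$\Phi$ has constant sign there, and~\eqref{eq-rho} gives
$\rho(t)\ll|\xi|X^{-\eta/d}$. We apply Lemma~\ref{lm-phase} to $\fd$,
and also to $\fd'$ if it occurs. The archimedean factors are
$1+O(X^{c-\eta/d})$. Up to this error, $F(m+t\gamma)$ is a product of
functions bounded by $1$, whose periods are the prime powers exactly
dividing $(Q\Nm(\fc\fd\fd'))^2$. This number is $X^{O(1)}$, and by part
(2) of Proposition~\ref{pr-lines} each of the periods is at most
$T^{1/4}$.

Let $p>X^{c'}$ be the prime given by that same part. The factors
belonging to the other primes can be grouped into $J=O(1)$ functions
with periods at most $T^{1/2}$. Outside $O(1)$ classes modulo $p$, the
factor at $p$ is $e_p(-\theta_0\rho(t))$, where
$$
\theta_0=\pm\frac{\Nm\fc}{\Nm\fd}\qquad\text{or}\qquad
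\theta_0=\pm\Nm\fc\,\Big(\frac1{\Nm\fd}-\frac1{\Nm\fd'}\Big).
$$
This is a $p$-adic unit, since $\Nm\fd$ and $\Nm\fd'$ are distinct and
smaller than $p$.

Embed $K$ in $\Qq_p$. The leading coefficient of $\Phi$ is a unit, and
$p^3$ does not divide its discriminant. So exactly one pair of roots is
congruent modulo $p$. It has the form $a=a_{1,\tau}$,
$a'=a_{1,\tau\sigma_0}$, and $a-a'$ has valuation $1$. Thus $\Phi'(a)$
has valuation $1$, we have $\Phi'(a')\equiv-\Phi'(a)\mods{p^2}$, and
$\Phi'$ is a unit at the other roots. For $p\nmid\Phi(t)$, it follows
from~\eqref{eq-rho} that
$$
\rho(t)\equiv\frac{\tau(\xi-\sigma_0(\xi))}{\Phi'(a)(t-a)}\mods{\Zz_p}.
$$
The numerator is a unit, because $0<\Nm(\xi-\sigma_0(\xi))\ll X^{cd}$
and $p>X^{c'}$. Lemma~\ref{lm-vdc} now gives
$$
\Ee_{t\in[T]}F(m+t\gamma)\ll X^{-c'/2^{J+1}}+X^{c-\eta/d},
$$
and Proposition~\ref{pr-weyl} follows.

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{sec-proof}

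\subsection{Bilinear sums}

Let $x<x'\le X=2x$. Let $c_1\le1/4$ be an exponent for which
Proposition~\ref{pr-weyl} holds with $k=1$ and $\eta=1/2$, and suppose
that $|\xi|\le X^{c_1}$. Let $1\le N\le X^{c_1}/2$, and let $\alpha_\fm$
and $\beta_\fd$ be coefficients bounded by $X^{o(1)}$. Then
\begin{equation}\label{eq-bilinear}
  \sum_{N\le\Nm\fd<2N}\ \sum_{x<\Nm(\fd\fm)\le x'}\alpha_\fm\beta_\fd\,\psi(\fd\fm)
  \ll X^{1+o(1)}N^{-1/2}.
\end{equation}
Indeed, by the Cauchy--Schwarz inequality in $\fm$, the square of the
left side is
$$
\ll\frac{X^{1+o(1)}}N\sum_{\fd,\fd'}\Big|\sum_{\fm}\psi(\fd\fm)\overline{\psi(\fd'\fm)}\Big|,
$$
where $\Nm\fm\asymp X/N$ lies in an interval depending on $\fd$ and
$\fd'$. There are $\ll NX^{o(1)}$ pairs with $\Nm\fd=\Nm\fd'$, for which
we use the trivial bound. For the other pairs, the inner sum is
$\ll X^{1-c_1}/N$ by Proposition~\ref{pr-weyl}. This
proves~\eqref{eq-bilinear}.

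\subsection{Proof of Theorem~\ref{thm2}}

Put $\eta=c_1/3$, and fix an integer $J>1/\eta$. Let $c_2\le\eta$ be an
exponent for which Proposition~\ref{pr-weyl} holds with this $\eta$ and
every $k\le J$, and suppose that $|\xi|\le X^{c_2}$. Heath-Brown's
identity~\cite{hb-identity}, applied to the Dedekind zeta function,
states that for $\Nm\fn\le X$ the von Mangoldt function of $K$ is
$$
\Lambda_K(\fn)=\sum_{j=1}^J(-1)^{j-1}\binom Jj
\sum_{\substack{\fa_1\cdots\fa_j\fm_1\cdots\fm_j=\fn\\ \Nm\fa_i\le X^{1/J}}}
\mu(\fa_1)\cdots\mu(\fa_j)\log\Nm\fm_1.
$$
Insert this in the sum of $\Lambda_K(\fn)\psi(\fn)$ over
$x<\Nm\fn\le x'$, and restrict the norm of each variable to a range
$[N,2N)$. Call a variable \emph{large} if $N\ge X^\eta$, and
\emph{small} otherwise. All the $\fa_i$ are small.

Suppose first that the product of the numbers $N$ belonging to the
small variables is at least $X^{c_2/2}$. Then some subproduct lies
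between $X^{c_2/2}$ and $X^{2\eta}$. We combine the corresponding
variables into $\fd$ and the others into $\fm$.
By~\eqref{eq-bilinear}, the contribution is $\ll X^{1-c_2/4+o(1)}$.

Otherwise, we fix the small variables, whose product $\fd$ has norm
$\ll X^{c_2/2}$. There are between $1$ and $J$ large variables, and
they carry no coefficients once the logarithm is removed by partial
summation. Proposition~\ref{pr-weyl} bounds the total contribution by
$X^{1-c_2+o(1)}$. Therefore
$$
\sum_{x<\Nm\fn\le x'}\Lambda_K(\fn)\psi(\fn)\ll x^{1-c_2/5}.
$$
Higher powers of prime ideals contribute $\ll x^{1/2+o(1)}$. For a
prime ideal, $\psi(\fp)$ equals $e(\xi_\fp/p)$ if $\fp$ lies above a
totally split prime $p$, and $0$ otherwise. We use partial summation,
add up the dyadic ranges between $x^{1/2}$ and $x$, and bound the rest
trivially. This proves part (1) with $\delta=c_2/5$.

For part (2), we apply part (1) to
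$\xi=h_1\xi_1+\cdots+h_r\xi_r$, for the non-zero $h\in\Zz^r$ whose
coordinates are at most a small constant times $x^\delta$. There are
$\gg x/\log x$ prime ideals in the sum. The
Erd\H os--Tur\'an--Koksma inequality then bounds the discrepancy by
$O(x^{-\delta}(\log x)^{r+1})$.

\subsection{Proof of Theorem~\ref{thm1}}

Let $K$ be the splitting field of $f$, and $\xi\in\cO$ a root. Apart
from finitely many exceptions, $f$ has $n$ distinct roots modulo $p$
exactly when $p$ is totally split in $K$. Each of these roots is then
equal to $\xi_\fp$ for exactly $d/n$ of the prime ideals $\fp$ above
$p$. The result follows from Theorem~\ref{thm2}, (2), applied to
$\xi,\xi^2,\ldots,\xi^{n-1}$.

\section{Remarks on other Galois groups}\label{sec-remarks}

Assumption~\ref{ass} is used only to prove
Proposition~\ref{pr-lines}. Sections~\ref{sec-weyl}
and~\ref{sec-proof} show that Theorem~\ref{thm2} is true for every
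Galois field for which the conclusion of that proposition holds. For
normal polynomials, the conjecture for prime moduli is thus reduced to
a question about friable values of discriminants.

If $\sigma$ has order at least $4$, then $\omega-\sigma^2(\omega)$ is a
linear function of $\omega-\sigma(\omega)$, but its norm is a different
factor of the discriminant. No translation fixes the second form while
moving the first, so Step~2 of Section~\ref{sec-main} cannot separate
them. One would need a version of Proposition~\ref{pr-weight} which
makes several norm forms friable at once. For an element of order $4$,
these are a quartic and a quadratic form, in three variables over the
fixed field.

The primes at which $f$ has a root but does not split raise a
different difficulty. They are not seen by the primes of degree one of
the splitting field, so one must take $m_i$ in a field that is not
normal. The forms $m_i-\sigma(m_j)$ then range over proper subspaces of
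larger fields, and Proposition~\ref{pr-weight} does not apply to them.

\end{document}
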